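\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\n{{\mathbf n}}
\def\si{{\sigma}}
\def\ga{{\gamma}}
\def\Ga{{\Gamma}}
\def\La{{\Lambda}}
\def\eps{{\epsilon}}
\def\con{\leftrightarrow}
\def\ncon{\nleftrightarrow}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{The critical temperature of Ising ferromagnets\\ with arbitrary couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ferromagnetic Ising model on $\Z^d$, $d\ge2$, with an arbitrary summable interaction having the symmetries of the lattice, normalized so that mean field theory predicts $\beta_c=1$. We prove that $\beta_c-1$ agrees, within an absolute factor, with the solution of a Hartree equation for the random walk whose steps are the couplings. The ratio tends to one with the vanishing of the Ginzburg parameter, uniformly in the dimension, range and shape of the interaction. The proof uses neither contours nor reflection positivity. It also gives the bound $\chi\le C(\beta_c-\beta)^{-3}$ for the susceptibility on every finitely generated group which is not virtually cyclic, and the threshold $\ga^{2/3}$ conjectured for layered Kac systems.
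\end{abstract}

\section{Introduction}

We study the Ising model on a countably infinite group $\Ga$ with identity $o$, the main case being $\Ga=\Z^d$. The couplings are given by a \emph{kernel}, that is, a symmetric matrix $J(x,y)\ge0$ which is invariant under left translations, vanishes on the diagonal and has row sums equal to $1$. The formal Hamiltonian is
\begin{equation}
H(\si)=-\frac12\sum_{x,y}J(x,y)\si_x\si_y,\qquad \si_x\in\{-1,+1\}.
\end{equation}
Let $G(x,y)$ be the two point function at inverse temperature $\beta$ in the infinite volume state with free boundary conditions. We set $\chi=\sum_xG(o,x)$ and $\beta_c=\sup\{\beta:\chi<\infty\}$. By \cite{ABF,DT} the plus and minus DLR measures coincide for $\beta<\beta_c$ and differ for $\beta>\beta_c$.

Mean field theory predicts $\beta_c=1$ for every kernel, and we ask how large the error is. The answer involves only the return probabilities $p_m=J^m(o,o)$ of the random walk with transition matrix $J$. For $\delta>0$ let
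\begin{equation}\label{AB}
A(\delta)=\sum_{m\ge2}\frac{p_m}{(1+\delta)^{m-1}},\qquad
B(\delta)=\sum_{m\ge2}\frac{(m-1)\,p_m}{(1+\delta)^{m}}.
\end{equation}
On $\Z^d$ these are the integrals of $\hat J^2/(1+\delta-\hat J)$ and of $\hat J^2/(1+\delta-\hat J)^2$ for the Haar probability of the torus $\T^d$. On any group the spectral theorem gives the same formulas, and hence
\begin{equation}\label{BA}
\frac{A(\delta)}{2+\delta}\le B(\delta)\le\frac{A(\delta)}{\delta},\qquad
\frac{p_2}{1+\delta}\le A(\delta)\le\frac{p_2}{\delta}.
\end{equation}
We define the \emph{Hartree shift} $\delta_*$ and the \emph{Ginzburg parameter} $b$ by
\begin{equation}
A(\delta_*)=\delta_*,\qquad b=B(\delta_*).
\end{equation}
The solution is unique since $A$ decreases. By \eqref{BA}, $p_2/2\le\delta_*\le\sqrt{p_2}\le1$ and $\delta_*/3\le b\le1$.

We call a kernel on $\Z^d$ \emph{cubic} if it is invariant under permutations and sign changes of the coordinates. Our principal theorem applies to all of them.

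\begin{thm}\label{main}
There is an absolute constant $C$ such that, for every $d\ge2$ and every cubic kernel on $\Z^d$,
\begin{equation}\label{eq:main}
\frac{\delta_*}{1+C\sqrt b}\;\le\;\beta_c-1\;\le\;(1+C\sqrt b)\,\delta_*,
\end{equation}
and, for $1\le\beta<\beta_c$,
\begin{equation}\label{eq:CW}
\beta_c-\beta-C\sqrt b\,\delta_*\;\le\;\frac1{\chi}\;\le\;\beta_c-\beta .
\end{equation}
The lower bound in \eqref{eq:main} holds for every kernel on every group.
\end{thm}

Since $b\le1$, \eqref{eq:main} always determines $\beta_c-1$ within an absolute factor, and it gives the exact leading term whenever $b\to0$. By \eqref{eq:CW} the Curie--Weiss law holds, centered at the true critical point, outside a window of width $\sqrt b\,\delta_*$. Nothing is assumed on the range, decay or regularity of $J$: it may be lacunary, or live on many scales at once. For instance, a sequence of cubic kernels in any dimensions $d\ge2$ has $\beta_c\to1$ if and only if $\max J\to0$.

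That the bubble $B$ measures the error of mean field theory is the content of Ginzburg's criterion \cite{Gz}; see \cite{LBB,PRV} for the corresponding expansions. The rigorous results we know concern particular families of kernels. For Kac potentials of range $\ga^{-1}$, the convergence $\beta_c\to1$ was proved by contour methods in \cite{CP,BZ}. In two dimensions a lower bound of order $\ga^2\log\ga^{-1}$ on the shift is due to Cassandro, Marra and Presutti \cite{CMP}, and a shift of this order appears in the dynamical scaling limit of \cite{MW}. For reflection positive kernels there are the infrared bounds of \cite{FSS,BF}. For $d>4$, $\beta_c=1+O(\ga^d)$ follows from \cite{DMPS}, and sharp asymptotics for related models above their critical dimension are in \cite{HS}. For a smooth Kac profile $j$ with variance $D$ in each coordinate, the local limit theorem gives $b\to0$, and Theorem \ref{main} becomes
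\[
\beta_c-1\sim\frac{\ga^2\log\ga^{-1}}{\pi D}\quad(d=2),\qquad
\beta_c-1\sim\ga^d\sum_{m\ge2}j^{*m}(0)\quad(d\ge3).
\]

The upper bound comes from a criterion which needs no symmetry, Theorem \ref{crit} below. We were led to it by the layered system of Fontes, Marchetti, Merola, Presutti and Vares \cite{FMMPV}. This is the model on $\Z^2$ at inverse temperature $1$, with coupling $\eps$ between vertical neighbors and coupling $j_\ga(x-y)=c_\ga\ga j(\ga(x-y))$ between distinct sites $x,y$ of a horizontal line. Here $j$ is an even $C^1$ probability density on $\mathbb R$ supported in $[-1,1]$ with $j(0)>0$, and $c_\ga$ makes the horizontal couplings of a site add up to $1$. They proved that the plus and minus measures $\mu^\pm_\ga$ differ when $\eps>0$ is fixed and $\ga$ is small, and they conjectured the following.

\begin{thm}\label{layer}
There are $0<\kappa_-<\kappa_+$ such that, for all small $\ga$, $\mu^+_\ga\ne\mu^-_\ga$ if $\eps\ge\kappa_+\ga^{2/3}$, and $\mu^+_\ga=\mu^-_\ga$ if $\eps\le\kappa_-\ga^{2/3}$.
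\end{thm}

The Lebowitz--Penrose limit of this system was found in \cite{CCP}. For the analogous independent percolation model the exponent is $2/5$ \cite{MVX}. Remark (b) after the main theorem in the arXiv version of \cite{MVX} infers by an FK comparison that the exponent $2/3$ cannot be right for the Ising model. However, the FK weight of a horizontal bond is $1-e^{-2j_\ga}$. The dominating percolation thus has mean horizontal degree close to $2$, whereas the theorem of \cite{MVX} concerns mean degree $1$.

The same argument bounds the susceptibility all the way to the critical point.

\begin{thm}\label{chi}
Let $\Ga$ be finitely generated and not virtually cyclic, and suppose that the support of $J(o,\cdot)$ generates $\Ga$. Then $\beta_c<\infty$ and there is $C_J$ such that $\chi\le C_J(\beta_c-\beta)^{-3}$ for all $\beta<\beta_c$.
\end{thm}

The finiteness of $\beta_c$ is known \cite{DGRSY}; see also \cite{HST} for percolation under isoperimetric assumptions. We obtain a short new proof of it. Power bounds on $\chi$ follow from reflection positivity \cite{AG} or hold in mean field regimes, but we know of no earlier one valid for every finite range ferromagnet on $\Z^2$ or $\Z^3$.

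The method combines two classical inequalities. That of Aizenman and Graham \cite{AG} says that $\chi$ grows quickly with $\beta$ when the bubble of $G$ is small. Ginibre's form of the second Griffiths inequality \cite{Gi} implies that $\chi$ grows quickly when the $\ell^1$ norm of the gradient of $G$ is large. By isoperimetry one of the two always applies, so that $\chi$ blows up. To obtain the right scale the gradient must be taken along $1/\delta_*$ steps of the walk rather than one, and we prove a third inequality which allows this.

We do not claim that the error $\sqrt b$ is optimal. We do not determine the limit of the threshold in Theorem \ref{layer} divided by $\ga^{2/3}$, nor do we treat the second conjecture of \cite{FMMPV}, on coupled $\phi^4_1$ fields.

Outline of the paper: Section \ref{sec:cur} contains the finite volume estimates, and Section \ref{sec:diff} turns them into inequalities for $d\chi/d\beta$ and proves Theorem \ref{chi}. The general upper bound on $\beta_c$ is in Section \ref{sec:up}. In Section \ref{sec:iso} we show that its hypothesis is automatic for cubic kernels. The lower bound is in Section \ref{sec:low}, and Section \ref{sec:end} completes the proofs. Two auxiliary estimates are left to the Appendices.

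\medskip
\emph{Notation.} Unless otherwise stated $c,C$ are positive absolute constants which may change from line to line. Inequalities between matrices are entrywise, $\|\cdot\|$ is the norm of $\ell^2(\Ga)$, and $G_o=G(\cdot,o)$. For an invariant matrix $M$ we write $\tr M=M(o,o)$, so that $\tr(MM')=\tr(M'M)$. We use the Griffiths, FKG, GHS and Lebowitz inequalities in their standard forms \cite{FFS}.

\section{Currents}\label{sec:cur}

In this section $V\subset\Ga$ is finite and $G$ is the two point function in $V$ with free boundary conditions. For $S\subset V$, $G_S$ is the two point function in $S$, set to $0$ if an argument is outside $S$. Thus $G_S\le G$. The first bound below is the Simon--Lieb inequality \cite{S,Li} and the second is a converse to its simplest case. Both are proved in Appendix \ref{app:A}.

\begin{prop}\label{local}
Let $S\subset V$. For $y\in S$ and $u\in V$,
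\begin{equation}\label{SL}
G(y,u)\le G_S(y,u)+\beta\sum_{z\in S,\;z'\in V\setminus S}G_S(y,z)J(z,z')G(z',u).
\end{equation}
If $u\in S$ and $\beta^2\sum_{z,z'\in V}J(u,z)G(z,z')J(z',u)\le\eta\le1$, then for all $y\in V$
\begin{equation}\label{RS}
G_S(y,u)\ge(1-\eta)\beta\sum_zJ(u,z)G_S(y,z),\qquad
\beta\sum_zJ(u,z)G_S(u,z)\le\eta .
\end{equation}
\end{prop}

{\bf The switching lemma.} A current $\n$ assigns a nonnegative integer to each unordered pair $e$ of sites of $V$. Its weight is $W(\n)=\prod_e(\beta J_e)^{\n_e}/\n_e!$, and $\partial\n$ is the set of sites of odd degree. For an event $\mathcal E$ depending on $\n_1+\n_2$ put
\[
[U;U';\mathcal E]=\Big(\sum_{\partial\n=\emptyset}W(\n)\Big)^{-2}
\sum_{\partial\n_1=U,\;\partial\n_2=U'}W(\n_1)W(\n_2)\mathbf 1_{\mathcal E}.
\]
For the sure event this equals $\langle\si_U\rangle\langle\si_{U'}\rangle$. We write $xy$ for $\{x\}\triangle\{y\}$, and likewise for more sites, which need not be distinct. Connections refer to the pairs with $\n_1+\n_2>0$, and $\mathcal C(u)$ is the cluster of $u$. The switching lemma \cite{A} states that
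\begin{equation}\label{switch}
[U;uv;\mathcal E]=[U\triangle uv;\emptyset;\mathcal E\cap\{u\con v\}].
\end{equation}

Our basic object is
\[
P(x,u;y,v)=[xuyv;\emptyset;\;x\con u,\;y\con v,\;u\ncon v]=P(y,v;x,u).
\]
Every cluster contains an even number of sources, so \eqref{switch} gives
\begin{gather}
\langle\si_x\si_y;\si_u\si_v\rangle=P(x,u;y,v)+P(x,v;y,u),\label{cov}\\
G(x,u)G(y,v)-P(x,u;y,v)=G(x,v)G(y,u)-P(x,v;y,u)\ge0,\label{wr}
\end{gather}
both sides of \eqref{wr} being the weight of the event that the four sites are connected. In particular we recover Ginibre's inequality \cite{Gi},
\begin{equation}\label{gin}
|G(x,u)G(y,v)-G(x,v)G(y,u)|\le\langle\si_x\si_y;\si_u\si_v\rangle .
\end{equation}

Let $\nu_{xv}(D)=[xv;\emptyset;\mathcal C(v)=D]$. Once a cluster is fixed, the two currents are unconstrained in its complement, except for their sources. This and \eqref{switch} give
\begin{gather}
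P(x,v;y,u)=\sum_D\nu_{xv}(D)\,G_{V\setminus D}(y,u),\label{cond}\\
\sum_D\nu_{xv}(D)=G(x,v),\qquad\sum_{D\ni y}\nu_{xv}(D)=G(x,y)G(y,v).\label{mass}
\end{gather}
The next lemma is a relative of the monotonicity properties in \cite[Appendix A]{AD}.

\begin{lem}\label{loss}
For all $x,y,z,u,v\in V$,
\[
\sum_{D\ni u}\nu_{xv}(D)\,G_{V\setminus D}(y,z)\le G(u,v)\,P(x,u;y,z).
\]
\end{lem}

\begin{proof}
Let $\mathcal E=\{x\con u,\;y\con z,\;u\ncon z\}$. The left hand side equals $[xvyz;\emptyset;\mathcal E\cap\{u\con v\}]$, which is $[xuyz;uv;\mathcal E]$ by \eqref{switch}. We now fix the cluster $D'$ of $z$. Outside $D'$ the currents have sources $xu$ and $uv$, so the expression equals
\[
\sum_{D'}\nu_{yz}(D')\,G_{V\setminus D'}(x,u)\,G_{V\setminus D'}(u,v).
\]
Bound the last factor by $G(u,v)$ and use \eqref{cond}.
\end{proof}

\section{Reduction to a differential inequality}\label{sec:diff}

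We return to infinite volume and take $0<\beta<\beta_c$. By \eqref{cov} and \eqref{wr}, $P$ is a polynomial in the spin correlations and $P(x,u;y,v)\le G(x,u)G(y,v)$. It therefore converges as $V\uparrow\Ga$, and dominated convergence applies to all the sums below. For a symmetric, invariant, stochastic matrix $K$ we define
\[
\pi(u,v)=\sum_{x,y}P(x,u;y,v),\qquad\pi_K=\tr(K\pi).
\]
The matrix $\pi$ is symmetric and invariant, and $0\le\pi\le\chi^2$. Differentiate in finite volume, integrate in $\beta$ and let $V\uparrow\Ga$. We find that $\chi$ is locally absolutely continuous and that, almost everywhere,
\[
\frac{d\chi}{d\beta}=\frac12\sum_{y,u,v}J(u,v)\langle\si_o\si_y;\si_u\si_v\rangle=\pi_J,
\]
by translation invariance and \eqref{cov}. We shall use the variables
\begin{equation}\label{vars}
r=\frac1\chi,\qquad\rho=\frac{\pi_J}{\chi^2}=-\frac{dr}{d\beta}\in[0,1],\qquad
\mathcal B=\tr(JG^2)=\langle G_o,JG_o\rangle .
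\end{equation}

Two standard facts will be needed. In finite volume $\chi_V=\max_x\sum_yG_V(x,y)$ satisfies $d\chi_V/d\beta\le\chi_V^2$. Hence $1/\chi$ is $1$-Lipschitz on $[0,\infty)$ and
\begin{equation}\label{lip}
r\le\beta_c-\beta .
\end{equation}
Moreover \eqref{SL} with $S=\{y\}$ gives
\begin{equation}\label{simon}
G\le\mathrm{Id}+\beta JG .
\end{equation}

The first inequality of the next proposition is that of Aizenman and Graham \cite{AG}. We include a proof, since it is short given Lemma \ref{loss}.

\begin{prop}\label{three}
For $0<\beta<\beta_c$ and $K$ as above,
\begin{gather}
1-\rho\le(r+\beta\rho)\,\mathcal B,\label{AG}\\
\frac12\sum_{u,v}K(u,v)\,|G_o(u)-G_o(v)|\le\frac{\pi_K}\chi.\label{TV}
\end{gather}
If $\eta=\beta^2\tr(J^2G)<1$, then also
\begin{equation}\label{step}
J\pi\le\frac{\pi}{(1-\eta)\beta}+\pi_J\,G .
\end{equation}
\end{prop}

\begin{proof}
In finite volume, \eqref{cond} and \eqref{mass} give
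\[
G(x,v)G(y,u)-P(x,v;y,u)=\sum_D\nu_{xv}(D)\big[G(y,u)-G_{V\setminus D}(y,u)\big].
\]
For the terms with $y\in D$ we use \eqref{mass}. For the others we use \eqref{SL} with $S=V\setminus D$, and then Lemma \ref{loss} with $z'$ in the role of $u$. The right hand side is thus at most
\[
G(x,y)G(y,v)G(y,u)+\beta\sum_{z,z'}J(z,z')G(z',u)G(z',v)P(x,z';y,z).
\]
Letting $V\uparrow\Ga$ and summing over $x,y$ we get $\chi^2-\pi(u,v)\le(\chi+\beta\pi_J)G^2(u,v)$. Averaging against $J(u,\cdot)$ gives \eqref{AG}.

Sum \eqref{gin} over $y$, inside the absolute value, and then over $x$. This gives
\[
\chi\sum_x|G(x,o)-G(x,v)|\le2\pi(o,v).
\]
Average against $K(o,v)$ and translate by $x^{-1}$ to obtain \eqref{TV}.

Finally $\eta=\beta^2(JGJ)(u,u)$, so by Griffiths' inequality the hypothesis of \eqref{RS} holds in every finite volume. Using \eqref{cond}, \eqref{RS} and Lemma \ref{loss},
\begin{align*}
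P(x,v;y,u)&\ge(1-\eta)\beta\sum_zJ(u,z)\sum_{D\not\ni u}\nu_{xv}(D)\,G_{V\setminus D}(y,z)\\
&\ge(1-\eta)\beta\sum_zJ(u,z)\big[P(x,v;y,z)-G(u,v)P(x,u;y,z)\big].
\end{align*}
Letting $V\uparrow\Ga$ and summing over $x,y$ gives \eqref{step}.
\end{proof}

{\bf From the gradient to the bubble.} For finite $S\subset\Ga$ let $\partial_KS=\sum_{x\in S,\,y\notin S}K(x,y)$. For $q\in(1,2]$ and $L\in\{\mathrm{Id},K\}$, let $I_q(L,K)\in(0,\infty]$ be the smallest constant such that
\begin{equation}\label{Iq}
\|L\mathbf 1_S\|^2\le I_q(L,K)\,|S|^{2-q}(\partial_KS)^q\qquad\text{for all finite }S .
\end{equation}

\begin{lem}\label{coarea}
If $I_q(L,K)<\infty$, then $\|LG_o\|^2\le I_q(L,K)\,\chi^2\,(\pi_K/\chi^2)^q$.
\end{lem}

\begin{proof}
Let $S_t=\{G_o>t\}$. Then $G_o=\int_0^\infty\mathbf 1_{S_t}dt$ and $\int|S_t|\,dt=\chi$, while $\int\partial_KS_t\,dt$ is the left hand side of \eqref{TV}. By the inequalities of Minkowski and H\"older,
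\[
\|LG_o\|\le I_q^{1/2}\int|S_t|^{1-q/2}(\partial_KS_t)^{q/2}dt\le I_q^{1/2}\chi^{1-q/2}(\pi_K/\chi)^{q/2}.\qedhere
\]
\end{proof}

\begin{prop}\label{poly}
Suppose $I_q(\mathrm{Id},J)\le I$ with $1\le I<\infty$, and let $a=(q-1)/(q+1)$. Then $\beta_c\le(1+2I/a)^2$ and, for $\beta<\beta_c$,
\[
\chi^{-a}\ge\frac{a\,(\beta_c-\beta)}{4I\sqrt{1+\beta_c}} .
\]
\end{prop}

\begin{proof}
By Lemma \ref{coarea}, $\mathcal B\le\|G_o\|^2\le I\rho^q/r^2$. By \eqref{AG} one of the inequalities
\[
\rho\ge\tfrac12,\qquad I\rho^q/r\ge\tfrac14,\qquad I\beta\rho^{q+1}/r^2\ge\tfrac14
\]
must hold. Since $r\le1$ and $1/q\le2/(q+1)$, each implies $\rho\ge r^{2/(q+1)}/(4I\sqrt{1+\beta})$. Hence
\[
-\frac{d}{d\beta}\,r^a\ge\frac{a}{4I\sqrt{1+\beta}} .
\]
Integrate over $[0,\beta_c)$, using $r(0)=1$, and over $[\beta,\beta_c)$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{chi}.} Some finite subset of the support of $J(o,\cdot)$ generates $\Ga$. A finitely generated group which is not virtually cyclic has at least quadratic growth \cite{WD}. By \cite{CSC}, in its Cayley graphs the boundary of a finite set $S$ then has size at least a constant times $|S|^{1/2}$. So $I_2(\mathrm{Id},J)<\infty$, and Proposition \ref{poly} applies with $a=1/3$.\qed

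\section{The upper bound}\label{sec:up}

Given $\delta\in(0,\frac12]$ and $q\in(1,2]$ we set
\begin{equation}\label{defw}
n=\lceil1/\delta\rceil,\qquad K=J^n,\qquad w=\delta^{-2}I_q(K,K),
\end{equation}
and abbreviate $A=A(\delta)$, $B=B(\delta)$. The number $w$ plays the role of $B$ when the walk is more than one dimensional after time $n$.

\begin{thm}\label{crit}
There are absolute constants $\delta_0>0$ and $C_0\ge1$ with the following property. Let $J$ be any kernel on any group, $\delta\le\delta_0$, $q\in(1,2]$ and
\[
\tau=C_0\,\delta\Big(B+\frac{\sqrt w}{q-1}\Big).
\]
If $A+\tau<\delta$, then $\beta_c\le1+A+\tau$, and $1/\chi\ge\beta_c-\beta-\tau$ for $1\le\beta<\beta_c$.
\end{thm}

We begin with some remarks on the walk. By \eqref{AB}, for $\delta\le1$ and $N\le10/\delta$,
\begin{equation}\label{sums}
\sum_{m=1}^Np_m\le CA(\delta),\qquad\sum_{m=1}^Nm\,p_m\le CB(\delta),
\end{equation}
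since $p_1=0$. By Cauchy--Schwarz $J^m(x,y)\le p_{2\lfloor m/2\rfloor}$, and $p_{2m}$ is nonincreasing in $m$. Together with \eqref{sums} this yields
\begin{equation}\label{Kbd}
\max K\le C\delta A,\qquad p_{2n}\le C\delta^2B .
\end{equation}
We also need Thompson's mean field bound \cite{T} in the following form, proved in Appendix \ref{app:B}.

\begin{prop}\label{mf}
If $\beta\le1+\delta$, then in any finite volume with the added weight $\exp(h\sum_x\si_x)$, $h=\delta^{3/2}$, every spin has mean at most $3\sqrt\delta$.
\end{prop}

From now on $\beta_1=1/(1+\delta)$ and $\beta_2=\min\{\beta_c,1+\delta\}$.

\begin{lem}\label{apriori}
If $\delta_0$ is small enough, $\delta\le\delta_0$, $A\le\delta$ and $\beta_1\le\beta<\beta_2$, then
\[
\mathcal B\le C\big(B+\|KG_o\|^2\big),\qquad\pi_K\le C\pi_J .
\]
\end{lem}

\begin{proof}
We iterate \eqref{simon} $n$ times. Since $\beta^n\le C$,
\begin{equation}\label{split}
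G\le C(g+KG),\qquad g=\sum_{i=0}^{n-1}J^i .
\end{equation}
Let $g_o=g(\cdot,o)$. By \eqref{sums} both $\langle g_o,Jg_o\rangle=\sum_{i,l<n}p_{i+l+1}$ and $\|Jg_o\|^2=\sum_{i,l<n}p_{i+l+2}$ are at most $CB$. Insert \eqref{split} in $\mathcal B=\langle G_o,JG_o\rangle$ and bound the cross term by $\|Jg_o\|\,\|KG_o\|$. This proves the first claim.

Next we add the field $h$ of Proposition \ref{mf} in a finite volume $V$. By Griffiths' inequality $G_V(x,y)\le9\delta+\langle\si_x;\si_y\rangle_h$. By GHS the magnetization is concave in $h$, so
\[
\sum_x\langle\si_x;\si_y\rangle_h\le\langle\si_y\rangle_h/h\le3/\delta .
\]
Letting $V\uparrow\Ga$ and using \eqref{Kbd}, we get $KG\le9\delta+3\max K/\delta\le C\delta$. Hence \eqref{split} gives $\tr(J^lG)\le C\big(\sum_{i<n}p_{i+l}+\delta\big)$. By \eqref{sums} and $B\le A/\delta\le1$,
\begin{equation}\label{eta}
\eta=\beta^2\tr(J^2G)\le C\delta,\qquad\sum_{l=1}^n\tr(J^lG)\le C .
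\end{equation}
For $\delta_0$ small, $\eta<1$ and $1/((1-\eta)\beta)\le1+C\delta$. Multiply \eqref{step} by $J^l$ and take the trace:
\[
\pi_{J^{l+1}}\le(1+C\delta)\,\pi_{J^l}+\pi_J\tr(J^lG).
\]
Iterating for $1\le l<n$ and using \eqref{eta} proves the second claim.
\end{proof}

\noindent\emph{Proof of Theorem \ref{crit}.} The hypothesis implies $A\le\delta$, $B\le1$ and $w\le1$. The constants below depend on nothing else, in particular not on $C_0$.

\medskip
{\bf The initial condition.} At $\beta=\beta_1<1$, iterating \eqref{simon} gives $G\le\sum_i\beta^iJ^i$, so $\beta_1<\beta_c$ and $\eta\le\sum_{m\ge2}\beta^mp_m\le A$. Take $S=V\uparrow\Ga$ in \eqref{RS} and sum the first inequality over $y\ne u$. With the second inequality we obtain
\[
\chi-1\ge(1-\eta)(\beta\chi-\eta),\qquad\text{hence}\qquad r\le\frac1{1-\eta}-\beta .
\]
Therefore
\begin{equation}\label{init}
\beta_1+r(\beta_1)\le1+A+2A^2,\qquad r(\beta)\le3\delta\quad\text{for }\beta\ge\beta_1 .
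\end{equation}

{\bf The slope.} Let $\beta_1\le\beta<\beta_2$ and $\zeta=w\delta^2/r^2$. Lemmas \ref{coarea} and \ref{apriori} give
\begin{equation}\label{bub}
\mathcal B\le C(B+\zeta\rho^q).
\end{equation}
Suppose that $\rho<r$. Then \eqref{AG}, \eqref{init} and \eqref{bub} give
\[
1-\rho\le3r\mathcal B\le C(r+\delta^2r^{q-1})\le C\delta .
\]
For $\delta_0$ small this contradicts $\rho<3\delta$. Hence $\rho\ge r>0$, and \eqref{AG} yields
\[
\frac1\rho\le1+3\mathcal B\le1+CB+C\zeta\rho^q .
\]
The last term is at most $C\zeta$. If $1/\rho\ge\zeta^{1/(q+1)}$ it is also at most $C\zeta^{1/(q+1)}$. So in all cases
\begin{equation}\label{slope}
\frac1\rho\le1+\Phi(r),\qquad\Phi(r)=CB+C\min\{\zeta,\zeta^{1/(q+1)}\}.
\end{equation}

{\bf Integration.} Substituting $r=\delta\sqrt w\,t$,
\[
\int_0^{3\delta}\Phi(r)\,dr\le3C\delta B+C\delta\sqrt w\int_0^\infty\min\{t^{-2},t^{-2/(q+1)}\}\,dt .
\]
The last integral equals $2q/(q-1)$, and $2A^2\le6\delta B$ by \eqref{BA}. We can thus fix $C_0$ so that $2A^2+\int_0^{3\delta}\Phi\le\tau$. By \eqref{slope} and \eqref{vars}, for $\beta_1\le\beta<\beta_2$,
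\begin{equation}\label{time}
\beta_2-\beta\le\int_\beta^{\beta_2}(1+\Phi(r))\,\rho\,d\beta'\le r(\beta)+\int_0^{3\delta}\Phi(r)\,dr .
\end{equation}
At $\beta=\beta_1$, \eqref{time} and \eqref{init} give $\beta_2\le1+A+\tau<1+\delta$. Therefore $\beta_2=\beta_c$, and both claims follow.\qed

\section{Isoperimetry of cubic kernels}\label{sec:iso}

Let $\Ga=\Z^d$ and $K=J^n$, with any $n\ge1$. Integrals and the measure $|\cdot|$ on $\T^d$ refer to the Haar probability. Define
\begin{equation}
\La(k)=\sum_xK(0,x)\,|1-e^{ik\cdot x}|\;\ge\;1-\hat K(k).
\end{equation}
For finite $S$ we have $|\hat{\mathbf 1}_S(k)|\,|1-e^{ik\cdot x}|\le|S\triangle(S+x)|$. Averaging in $x$ gives $|\hat{\mathbf 1}_S|\,\La\le2\partial_KS$. Since also $|\hat{\mathbf 1}_S|\le|S|$, Parseval's identity shows that for any kernel on $\Z^d$
\begin{equation}\label{four}
I_q(L,K)\le4\int\hat L^2\La^{-q}\,dk .
\end{equation}

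We must then bound the measure of the sets $U_t=\{\La<t\}$. They are open and symmetric, and $U_s+U_t\subset U_{s+t}$. Moreover
\begin{equation}\label{half}
|U_t|\le\tfrac12\qquad\text{for }t\le\tfrac14 .
\end{equation}
Otherwise $U_t+U_t=\T^d$ and $\La<1/2$ everywhere, whereas $\int\La\ge1-p_n\ge1-\max J\ge1/2$.

The next proposition says that a cubic kernel cannot look one dimensional at any scale. It rests on Freiman's observation that a set with small sumsets has a large Fourier coefficient.

\begin{prop}\label{growth}
If $d\ge2$ and $J$ is cubic, then $|U_t|\le Ct^{7/4}|U_{1/4}|$ for $0<t\le1/4$.
\end{prop}

\begin{proof}
Put $a=(1-\cos(\pi/16))/16$ and fix an integer $m\ge16$ such that $2m^{7/4}(1-a)^{2m-2}\le1$. We claim that if $mt\le1/4$, then
\begin{equation}\label{claim}
|U_{mt}|\ge m^{7/4}|U_t|\qquad\text{or}\qquad|U_{16t}|\ge16^{7/4}|U_t| .
\end{equation}
Applying \eqref{claim} repeatedly we reach some $t'\in(1/(4m),1/4]$ with $|U_t|/t^{7/4}\le|U_{t'}|/t'^{7/4}$, which proves the proposition.

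Let $U=U_t$ and $\phi(x)=|U|^{-1}\int_U\cos(k\cdot x)\,dk$. By Parseval's identity, $\sum_x\phi(x)^2=1/|U|$. The $m$-fold convolution of $\mathbf 1_U/|U|$ is a probability density vanishing outside $U_{mt}$. Hence $\sum_x\phi(x)^{2m}\ge1/|U_{mt}|$, and by \eqref{half}
\[
\sum_{x\ne0}\phi(x)^{2m}\ge\frac1{2|U_{mt}|}.
\]
If $|\phi(x)|\le1-a$ for all $x\ne0$, the left hand side is at most $(1-a)^{2m-2}/|U|$, and the first alternative holds.

Otherwise $|\phi(x_0)|>1-a$ for some $x_0\ne0$. Then $x=2x_0$ satisfies $\phi(x)\ge2\phi(x_0)^2-1\ge1-4a$. Since $d\ge2$, some lattice symmetry maps $x$ to a vector $y$ linearly independent of $x$, and $\phi(y)=\phi(x)$ because $J$ is cubic. The map $\psi(k)=(k\cdot x,k\cdot y)$ is a homomorphism of $\T^d$ onto $\T^2$. Let
\[
Q=(-\pi/16,\pi/16)^2\subset\T^2,\qquad U'=U\cap\psi^{-1}(Q).
\]
Markov's inequality, applied to $1-\cos(k\cdot x)$ and to $1-\cos(k\cdot y)$, gives $|U'|\ge|U|/2$.

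For an open set $O\subset\T^d$ let $f_O(\theta)$ be the measure of $O\cap\psi^{-1}(\theta)$, for the translate of the Haar probability of $\ker\psi$. Then $|O|=\int_{\T^2}f_O$. If $k\in U'\cap\psi^{-1}(\theta)$, translation by $15k$ maps $U'\cap\psi^{-1}(\theta)$ into $U_{16t}\cap\psi^{-1}(16\theta)$. Thus $f_{U_{16t}}(16\theta)\ge f_{U'}(\theta)$. The map $\theta\mapsto16\theta$ is injective on $Q$ with Jacobian $256$, so
\[
|U_{16t}|\ge256\,|U'|\ge128\,|U|=16^{7/4}|U|.\qedhere
\]
\end{proof}

Summing over dyadic values of $t$ gives $\int_{U_{1/4}}\La^{-3/2}\le C|U_{1/4}|$. On $U_{1/4}$ we have $\hat K\ge3/4$, so $|U_{1/4}|\le2\int\hat K^2=2p_{2n}$. Outside $U_{1/4}$ we have $\La^{-3/2}\le8$. By \eqref{four}, every cubic kernel in dimension $d\ge2$ therefore satisfies
\begin{equation}\label{cubic}
I_{3/2}(J^n,J^n)\le Cp_{2n}\quad\text{for all }n\ge1,\qquad I_{3/2}(\mathrm{Id},J)\le C .
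\end{equation}

\section{The lower bound}\label{sec:low}

Here $J$ is any kernel on any group and $\delta=\delta_*$. Let $(X_i)$ be the walk with transition matrix $J$, and let $c_N$ be the probability that $X_0,\dots,X_N$ are distinct. Fisher's inequality \cite{F} bounds $G(x,y)$ by the sum, over self-avoiding paths from $x$ to $y$, of the product of $\tanh(\beta J)$ along the path. Thus $\chi\le\sum_N\beta^Nc_N$. Since $c_N$ is submultiplicative, for every $N\ge1$
\begin{equation}\label{saw}
\beta_c\ge c_N^{-1/N}\ge1+\frac{1-c_N}N .
\end{equation}
We choose $N=\lceil4\sqrt b/\delta\rceil$. As $\delta\le1$ and $\delta\le3b\le3\sqrt b$, we have $N\le5/\delta$ and $N\delta\le7\sqrt b$. By \eqref{sums},
\begin{equation}\label{sums2}
\sum_{m=1}^{2N}p_m\le C\delta,\qquad\sum_{m=1}^{2N}m\,p_m\le Cb .
\end{equation}
Call $[i,l]\subset[0,N]$ a \emph{loop} if $i<l$ and $X_i=X_l$, and let $Y$ be the number of loops. Then $1-c_N\ge(\E Y)^2/\E Y^2$.

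\medskip
{\bf The first moment.} We have
\[
\frac{\E Y}N=\sum_{m\ge2}p_m\Big(1-\frac{m-1}N\Big)_+
\ge\sum_{m\ge2}\frac{p_m}{(1+\delta)^{m-1}}\Big(1-\frac{m-1}N\Big)
=\delta-\frac{(1+\delta)b}N .
\]
By the choice of $N$ and \eqref{sums2},
\begin{equation}\label{first}
N\delta\,(1-\sqrt b/2)\le\E Y\le CN\delta\le C\sqrt b .
\end{equation}

{\bf The second moment.} Ordered pairs of distinct loops are of three kinds.
\begin{itemize}
\item The intervals have disjoint interiors. The two events are independent, and these pairs contribute at most $(\E Y)^2$.
\item One interval contains the other, and their lengths are $m$ and $m+m'$ with $m'\ge1$. The probability is $p_mp_{m'}$ and there are at most $N(m'+1)$ placements. By \eqref{sums2} the contribution is at most $CN\delta b$.
\item The intervals interlace, and their endpoints bound three consecutive stretches of lengths $l_1,l_2,l_3\ge1$. There are at most $N$ placements, and the probability is $\sum_x\prod_{i=1}^3J^{l_i}(o,x)$. If the largest length, say $l_3$, is at least $2$, this is at most $p_{2\lfloor l_3/2\rfloor}\,p_{l_1+l_2}$. By \eqref{sums2} these terms contribute at most $CN\delta b$. If all lengths are $1$, the probability is at most $p_2^{3/2}\le(2\delta)^{3/2}\le C\delta\sqrt b$.
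\end{itemize}
Hence $\E Y^2\le\E Y+(\E Y)^2+CN\delta\sqrt b\le(1+C\sqrt b)\,\E Y$, by \eqref{first}. Using \eqref{saw} and \eqref{first} once more,
\begin{equation}\label{lower}
\beta_c-1\ge\frac{1-\sqrt b/2}{1+C\sqrt b}\,\delta_*\ge\frac{\delta_*}{1+C'\sqrt b}.
\end{equation}

\section{Proof of Theorems \ref{main} and \ref{layer}}\label{sec:end}

\noindent\emph{Proof of Theorem \ref{main}.} The lower bound in \eqref{eq:main} is \eqref{lower}, and the upper bound in \eqref{eq:CW} is \eqref{lip}. For the rest let $\delta=M\delta_*$, where $M\ge1$ is an absolute constant fixed below.

Suppose first that $\delta\le\delta_0$, and take $q=3/2$ in Theorem \ref{crit}. By monotonicity and \eqref{BA},
\[
A(\delta)\le\delta_*=\delta/M,\qquad B(\delta)\le\min\{b,1/M\}.
\]
By \eqref{cubic} and \eqref{Kbd}, $w\le CB(\delta)$. So $\tau\le C_1\delta\sqrt{B(\delta)}$, with $C_1$ independent of $M$. Fix $M$ such that $1/M+C_1/\sqrt M<1$. Then $A(\delta)+\tau<\delta$ and $\tau\le C_1M\sqrt b\,\delta_*$, and Theorem \ref{crit} gives the two remaining inequalities.

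If $\delta>\delta_0$, then $\delta_*$ and $b\ge\delta_*/3$ are bounded below by an absolute constant. By \eqref{cubic} and Proposition \ref{poly}, $\beta_c$ is bounded above by an absolute constant. The two inequalities then hold for $C$ large enough.\qed

\medskip
\emph{Remark.} Cubic symmetry entered only through \eqref{cubic}. Suppose instead that $\Ga$ is any group and that, for some $R\ge1$ and $q\in(1,2]$, $p_{2nm}\le Rm^{-q}p_{2n}$ for all $n,m\ge1$. Given a finite nonempty $S$, let $K=J^n$, $y=|S|p_{2n}$ and $m=\lceil(2Ry)^{1/q}\rceil$. Then
\[
\partial_KS\ge\frac{\partial_{K^{2m}}S}{2m}\ge\frac{|S|(1-|S|p_{2nm})}{2m}\ge\frac{|S|}{4m},
\qquad(4m)^q\le64\max\{1,2Ry\}.
\]
Since $\|K\mathbf 1_S\|^2\le|S|\min\{1,y\}$, we get $I_q(K,K)\le128Rp_{2n}$ and $I_q(\mathrm{Id},J)\le128R$. Thus Theorem \ref{main} holds for these kernels too, with $C$ depending only on $R$ and $q$.

\medskip
\noindent\emph{Proof of Theorem \ref{layer}.} Constants may now depend on $j$, and $\ga$ is small. By Griffiths' inequality it suffices to treat $\eps=\kappa\ga^{2/3}$ for one large and one small value of $\kappa$. The layered system is our model at $\beta=1+2\eps$, for the kernel with
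\[
\hat J(k)=\frac{\hat j_\ga(k_1)+2\eps\cos k_2}{1+2\eps},\qquad k\in[-\pi,\pi]^2 .
\]
We have $j_\ga(x)\le C\ga\mathbf 1_{|x|\le1/\ga}$, and $j_\ga(x)\ge c\ga$ for $1\le|x|\le c/\ga$. Consequently
\begin{equation}\label{symb}
1-\hat J(k)\asymp\min\{1,k_1^2/\ga^2\}+\eps k_2^2,\qquad\hat J\ge-1+c,\qquad\int\hat j_\ga^2\le C\ga .
\end{equation}

{\bf Small $\kappa$.} Let $\delta=\lambda\ga^{2/3}$ and $\kappa\le\lambda$. On the strip $|k_1|\le\ga\sqrt\delta$ we have $1-\hat J\le C\delta$. Hence
\[
A(\delta)\ge c\ga\delta^{-1/2}=c\lambda^{-3/2}\delta\ge\delta
\]
for a suitable fixed $\lambda$. So $\delta_*\ge\lambda\ga^{2/3}$, and \eqref{lower} gives $\beta_c-1\ge c\lambda\ga^{2/3}$. This exceeds $2\eps$ if $\kappa$ is small.

\medskip
{\bf Large $\kappa$.} We apply Theorem \ref{crit} with $\delta=\eps$ and $q=3/2$. Split the integral for $A$ at $|k_1|=\ga$, and use \eqref{symb} and $\hat J^2\le2\hat j_\ga^2+8\eps^2$. This gives $A\le C(\ga\eps^{-1/2}+\eps^2)$, so that
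\begin{equation}\label{Alay}
B\le A/\eps\le C(\kappa^{-3/2}+\eps).
\end{equation}
To bound $w$, let $s=k_1^2/(\ga^2\eps)+k_2^2$ and $Z=k\cdot X_n$, where $X_0=0$ and $n=\lceil1/\eps\rceil$. Then $\E Z^2\asymp s$ and
\[
\E Z^4\le3(\E Z^2)^2+n\,\E(k\cdot X_1)^4\le Cs^2 .
\]
By H\"older's inequality $\E|Z|\ge c\sqrt s$. Since $|1-e^{iZ}|\ge|Z|-Z^2/2$, there is $s_0>0$ such that $\La\ge c\sqrt s$ for $s\le s_0$. For $s>s_0$, \eqref{symb} gives $\La\ge1-\hat J^n\ge c$. By \eqref{four}, \eqref{Kbd} and \eqref{Alay},
\[
w\le C\eps^{-2}\Big(p_{2n}+\int_{s\le s_0}s^{-3/4}dk\Big)\le C\big(B+\ga\eps^{-3/2}\big)\le C(\kappa^{-3/2}+\eps).
\]
Hence $A+\tau<\eps$ if $\kappa$ is large and then $\ga$ is small. Theorem \ref{crit} gives $\beta_c<1+\eps<1+2\eps$, so $\mu^+_\ga\ne\mu^-_\ga$.\qed

\appendix

\section{Proof of Proposition \ref{local}}\label{app:A}

By FKG, $\langle F\si_u\rangle\ge0$ at zero field whenever $F$ is an odd nondecreasing function of the spins. We also use the theorem of Ding, Song and Sun \cite[Corollary 1.3]{DSS}: in a finite ferromagnet with arbitrary real fields, the covariance of two spins is at most its value at zero field.

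Condition on the spins in $V\setminus S$. They produce the fields $h_z=\beta\sum_{z'\in V\setminus S}J(z,z')\si_{z'}$ in $S$. Let $m_y(h)$ be the conditional mean of $\si_y$. The conditional covariance of $\si_y$ and $\si_u$ is at most $G_S(y,u)$, so
\[
G(y,u)\le G_S(y,u)+\langle m_y(h)\si_u\rangle .
\]
Also $\partial m_y/\partial h_z\le G_S(y,z)$. The function $\sum_zG_S(y,z)h_z-m_y(h)$ is therefore odd and nondecreasing, and \eqref{SL} follows.

For \eqref{RS} we work in the volume $S$ and let $h=\beta\sum_{z\in S}J(u,z)\si_z$, so that $\langle h^2\rangle\le\eta$. The conditional mean of $\si_u$ given the other spins is $\tanh h$. Thus $\langle h\si_u\rangle=\langle h\tanh h\rangle\le\eta$. This is the second inequality, and it implies the first when $y=u$. The case $y\notin S$ is trivial. For $y\in S\setminus\{u\}$, note that $\tanh t-t+t^3/3$ is odd and nondecreasing. By FKG and Lebowitz' inequality,
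\[
G_S(y,u)=\langle\si_y\tanh h\rangle\ge\langle\si_yh\rangle-\tfrac13\langle\si_yh^3\rangle\ge(1-\langle h^2\rangle)\langle\si_yh\rangle .\qquad\qed
\]

\section{A mean field bound on the magnetization}\label{app:B}

We prove Proposition \ref{mf} by Newman's method of characteristics; see \cite{FFS}. Let $\bar m=3\sqrt\delta$, which we may suppose smaller than $1$. Then $h+\beta\bar m\le\bar m+4\delta^{3/2}<\bar m+\bar m^3/3$, so $\tanh(h+\beta\bar m)<\bar m$.

For $0\le t\le\beta$ let $m_x(t)$ be the mean of $\si_x$ at inverse temperature $t$ and field $h+(\beta-t)\bar m$. By GHS,
\[
\langle\si_x;\si_u\si_v\rangle\le m_u\langle\si_x;\si_v\rangle+m_v\langle\si_x;\si_u\rangle ,
\]
and therefore
\[
\frac{dm_x}{dt}\le\sum_u\langle\si_x;\si_u\rangle\Big(\sum_vJ(u,v)m_v-\bar m\Big).
\]
As long as $\max_vm_v\le\bar m$, all the $m_x$ are nonincreasing. Since $m_x(0)=\tanh(h+\beta\bar m)<\bar m$, we conclude that $m_x(\beta)<\bar m$.\qed

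\end{document}
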